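# SLE in the three-state Potts model: a proof for fluctuating boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gamsa and Cardy conjectured, on numerical evidence, that the spin interface of the critical three-state Potts model converges to SLE with $\kappa=10/3$ when one boundary arc carries spin 1 and the other fluctuates between spins 2 and 3. We prove this on the square lattice in every bounded Jordan domain, starting from the recent convergence theorem for Fortuin–Kasteleyn loops in the plane. We also show that the mixed boundary condition has a conformally invariant limit, and that every boundary field disfavouring one spin value leads to that same limit.

## 1 Introduction

Schramm Loewner evolution (SLE) is expected to describe an interface of a critical lattice model when the boundary conditions match those found on the two sides of the interface itself. For the three-state Potts model, Gamsa and Cardy [1] fixed the spins to 1 on one arc and let them take the values 2 and 3 on the other. The second arc carries the mixed boundary condition of conformal field theory [2, 3]. Their simulations, and later ones [4], support SLE with $\kappa=10/3$.

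Much is now known for free and wired boundaries. Miller, Sheffield and Werner [5, 6] constructed continuum Potts clusters by colouring a conformal loop ensemble (CLE). Köhler-Schindler and Lehmkuehler [7] proved that the lattice spin clusters converge to these, provided that the Fortuin–Kasteleyn (FK) loops converge to CLE. Convergence of the FK loops in the plane is Theorem 1.1(ii) of a recent OpenAI preprint [8].

These results do not cover the boundary conditions of [1]. An FK cluster touching the fluctuating arc has weight 2 instead of 3. This constraint has exponentially small probability under the free measure, and the usual monotonicity in the domain is lost. Models with such boundary weights [9] are expected to converge to boundary conformal loop ensembles (BCLE), which is still stated as a conjecture in [10]. We prove the following.

**Theorem 1.** *Let $(\Omega;a,b)$ be a bounded Jordan domain with two marked boundary points, approximated by domains of $\delta\mathbb Z^2$. With fluctuating boundary conditions, the spin interface of the critical three-state Potts model converges in law to chordal $\mathrm{SLE}_{10/3}$ from $a$ to $b$, uniformly up to reparametrisation.*

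The idea is to apply the boundary weight only to large clusters. Doing so to the free measure bounds the mixed boundary condition from one side. Doing so to the dual clusters of the wired measure bounds it from the other. Both bounds have scaling limits, and we show that these agree once the cutoff on the size is removed.

Section 2 defines the model and section 3 collects the continuum results. Section 4 contains the lattice estimates. The theorems are proved in section 5 and discussed in section 6. Appendix A gives the correlation inequality, and appendix B transfers the theorem of [8] to bounded domains.

## 2 The Potts model

A *lattice domain* $D_\delta$ is the part of $\delta\mathbb Z^2$ enclosed by a simple polygon, whose vertices form its boundary. We write $D_\delta\to D$ if the polygons converge uniformly, as curves, to $\partial D$. Each pair of equal neighbouring spins has weight $e^J=1+\sqrt3$. We call spin 1 *red* and both other spins *blue*.

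The *mixed* boundary condition makes every boundary spin blue. For *fluctuating* boundary conditions, two boundary edges converging to $a$ and $b$ divide the boundary into a red left arc $L$ and a blue right arc $R$. The interface $\gamma_\delta$ runs between these edges on the dual lattice, with red on its left. At faces with alternating colours it always turns the same way. Either choice is allowed, and red paths may or may not take diagonal steps accordingly.

We use the Edwards–Sokal coupling. A *cluster* is an FK cluster, and a *spin cluster* is a connected set of one colour. For $r\in\{2/3,1/2\}$, let $P^r$ be the free critical FK measure with $q=3$, its clusters being coloured blue independently with probability $r$. Let $P^r_S$ be this measure conditioned on a vertex set $S$ being blue. The Potts model has $r=2/3$. The value $r=1/2$ will arise by duality.

A configuration is *bluer* than another if it has more blue vertices, more open blue edges and fewer open red edges. "Increasing" refers to this order. We use two tools.

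**(F)** On any finite graph, increasing functions are positively correlated under $P^r_S$. The conditional law of the colours is monotone in the colours conditioned on. This is essentially due to Häggström [11]; see appendix A.

**(R)** If two opposite sides of a lattice quadrilateral (a *quad*) are at extremal distance at most $M$, an open path joins them with probability at least $c(M)>0$, whatever the boundary conditions. The same holds for dual paths [12].

Suppose that the boundary vertices are given weights in $[1,3]$, and that each cluster receives the least weight it contains, or 3 if it contains none. Such a *weighted measure* satisfies the FKG inequality. Its conditional law in a quad lies between the free and wired laws, so it obeys (R).

We use the standard consequences of (R):

- The expected number of interfaces crossing a fixed annulus is bounded.
- Long paths in a thin neighbourhood of a fixed curve are unlikely.
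- *Mixing:* a change on one side of a separating quad or annulus, of modulus bounded below, alters probabilities on the other side by a bounded factor.
- Five arms have exponent 2, and a sixth costs a further positive power [12, section 6]. Thus the limit has no interior point with six arms in the pattern $101010$ or $100100$, where 1 is open and 0 is dual.

The limit $\delta\to0$ is always taken first. Auxiliary sizes and sets are chosen to avoid the countably many values at which a limiting probability jumps.

## 3 Schramm Loewner evolution

Throughout, $\kappa=10/3$ and $\kappa'=24/5$. In $\mathrm{SLE}_\kappa(\rho_1;\rho_2)$ the weights refer to the left and right sides. The curve avoids a side whose weight is at least $\kappa/2-2=-1/3$.

### 3.1 Loop ensembles

The ensemble $\mathrm{BCLE}_{\kappa'}(\rho)$ of [5, section 7] consists of boundary-touching *true* loops and the complementary *false* loops. Both families are locally finite, and the false loops form a $\mathrm{BCLE}_{\kappa'}(\kappa'-6-\rho)$.

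Define a continuum FK configuration $\mathcal P(\rho)$ as follows. The true loops are the outer boundaries of the *boundary clusters*. Each complementary component is filled with an independent nested $\mathrm{CLE}_{\kappa'}$, wired inside true loops and free inside false loops. Then $\mathcal P(0)$ is the free configuration and $\mathcal P(-6/5)$ the wired one. Moreover,

$$\text{the dual of }\mathcal P(\rho)\text{ is }\mathcal P(-6/5-\rho).\tag{1}$$

We call the components of the complement of the boundary clusters *pockets*. They are Jordan domains, finitely many exceed any given diameter, and they contain independent copies of $\mathcal P(0)$.

By SLE duality [13], the union of the true loops touching a boundary arc, placed on the right, is bounded by an

$$\mathrm{SLE}_\kappa(-x;\,x-2),\qquad x=\tfrac23-\tfrac56\rho.\tag{2}$$

For $\rho=-6/5$ we have $x-2=-1/3$. Hence the pockets of the wired configuration do not touch the boundary.

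### 3.2 Colouring the clusters

Colour the clusters of $\mathcal P(0)$ blue with probability $r$. Spin clusters are obtained by joining touching clusters of one colour through finite chains and taking closures. The following facts are from [5, Theorem 7.2] and [6]; see also [7, 14].

The interface between two boundary points, with red on its left, is an $\mathrm{SLE}_\kappa(-\frac23-w;\,w-2)$. All these interfaces together cut the domain into red and blue Jordan *regions*, whose contents are conditionally independent. A blue region contains a copy of $\mathcal P(\rho_r)$, with its boundary clusters blue and its other clusters coloured independently. The parameters are:

| $r$ | $w$ | $\rho_r$ |
|---|---|---|
| $2/3$ | $1$ | $-2/5$ |
| $1/2$ | $2/3$ | $-4/5$ |

By (1), the two configurations $\mathcal P(\rho_r)$ are dual to each other. We write $\mathcal M_D$ for the coloured contents of a blue region at $r=2/3$, mapped conformally to $D$.

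### 3.3 Free and wired boundaries

If $D_\delta\to D$, the free and the wired FK loops converge to nested $\mathrm{CLE}_{\kappa'}$ in $D$. We deduce this from [8] in appendix B.

By [7, section 4], the coloured loops, the spin cluster boundaries and the interfaces of section 3.2 then converge jointly, with either convention for diagonal steps. The same holds for the loops and spin clusters of a wired domain with blue boundary. The wired case also follows from the free one by performing the coupling of appendix B inside a larger free domain. Finally, four arms of alternating colours have exponent $143/60>2$ [7].

Let $\mathcal R_\delta$ be the set of red paths, viewed as a closed set of continua in the Hausdorff topology. For $r=2/3$, convergence of the spin clusters implies $\mathcal R_\delta\to\mathcal R$, where $\mathcal R$ consists of single points and of continua lying in one red spin cluster.

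Indeed, every limit of red paths is of this kind. Conversely, a red spin cluster is a $\mathrm{CLE}_\kappa$ carpet, whose boundary loops are simple and disjoint [5]. A continuum in it can therefore be approximated by a path which avoids the outer loop and the finitely many large holes. On the lattice we follow this path and go around the small holes.

### 3.4 Red spin clusters avoid the boundary

**Lemma 1.** *Let $(\rho,r)$ be $(0,2/3)$ or $(-2/5,1/2)$. Colour the boundary clusters of $\mathcal P(\rho)$ blue, and the others blue with probability $r$. Then almost surely no red spin cluster touches $\partial D$.*

*Proof.* Three clusters cannot meet at an interior point, since this requires six arms. Each red spin cluster is therefore a spin cluster of the free configuration in one pocket $U$.

Suppose that it touches $\partial D$ at $p$. Pockets inside true loops do not touch $\partial D$, so $U$ lies in a false loop. Near $p$, it coincides with a component to the left of the curve (2), for a short enough arc containing $p$. Also, some interface in $U$ passes through $p$, touching the boundary on its blue side, where its weight is $w-2$. Countably many arcs and interfaces suffice for all $p$.

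Whether such a curve can hit a closed boundary set depends only on its weight on that side and on the domain near the set. This follows from local absolute continuity [13, 15]. It is thus enough to show that a curve with right weight $w-2$, drawn to the left of (2), avoids the points where (2) touches its arc.

Realise (2) as a flow line of a Gaussian free field. Draw a second flow line to its left, with the angle chosen so that its conditional law is $\mathrm{SLE}_\kappa(-x-w;\,w-2)$ in each component. Its unconditional law is then $\mathrm{SLE}_\kappa(-x-w;\,x+w-2)$ [13].

In our two cases $(x,w)=(2/3,1)$ and $(1,2/3)$. Both give $x+w-2=-1/3$, so the second curve avoids the arc. ∎

Only finitely many red spin clusters exceed a given diameter. So for a compact disc $K\subset D$, the probability that one of them joins $K$ to the boundary of a larger disc $K'$ tends to zero as $K'\uparrow D$.

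## 4 Lattice estimates

Fix a homeomorphism of the plane which maps $D$ conformally onto a square. Call a cluster *large* if its image has diameter at least $\varepsilon$.

### 4.1 Weighting only the large clusters

For $r\le s\le1$, define $Q^{r,s}_\varepsilon[S]$ as follows. Weight the free FK measure by $s^k$, where $k$ counts the large clusters meeting $S$. Colour these clusters blue, and the others blue with probability $r$. We omit $S$ when it is the whole boundary. Then

$$Q^{r,r}_\varepsilon=P^r(\,\cdot\mid E),\qquad E=\{\text{no large red cluster touches the boundary}\},$$

and the event $E$ is increasing.

**Lemma 2.** *$P^r_S$ is stochastically bluer than $Q^{r,s}_\varepsilon[S]$.*

*Proof.* In the second measure, colour the small clusters meeting $S$ blue as well. This only makes it bluer. If $N$ counts all clusters meeting $S$, the resulting measure has density proportional to

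$$s^kr^{-N}=s^{-(N-k)}(s/r)^N$$

with respect to $P^r_S$. Both $N$ and $N-k$ are functions of the blue edges, and neither increases when an edge is opened. The density is therefore decreasing, and (F) applies. ∎

### 4.2 Clusters near the boundary

**Lemma 3.** *Fix $d>0$. Under the free measure, the probability that a cluster of diameter at least $d$ comes within $\eta$ of the boundary without touching it tends to zero with $\eta$. The same holds for dual clusters under the wired measure, and for blue clusters under $Q^{r,r}_\varepsilon$, uniformly for small $\varepsilon$.*

*Proof.* Choose a polygon $\Gamma\subset D$ so close to $\partial D$ that, with high probability, every loop of diameter at least $d$ approaching the boundary meets $\Gamma$. This only requires open crossings of the collar at finitely many places.

From a given edge on $\Gamma$, follow the FK interface until it returns to $\Gamma$ or comes within $\eta$ of the boundary. The expected number of edges for which the second case occurs is bounded, uniformly in $\eta$.

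Condition on one such interface, and let $\lambda$ be its open side. Dyadic annuli about the boundary point nearest its tip contain disjoint unexplored quads joining $\lambda$ to the boundary. There are of order $\log(1/\eta)$ of them, each of bounded extremal distance. Each is crossed with conditional probability at least $c$. Summing over the starting edge proves the first claim, and the dual claim is identical.

Under $Q^{r,r}_\varepsilon$, every boundary cluster reaching the neighbourhood of $\Gamma$ is large. The conditional edge law there is thus a weighted measure, and the bound on the number of interfaces persists. The crossings of the collar may be required to be blue, and are then increasing events. So is the connection from $\lambda$ to the boundary, once we have conditioned on $\lambda$ being blue. By (F), conditioning on $E$ makes these events more likely. ∎

The proof also shows that the number of boundary vertices in a large boundary cluster tends to infinity in probability under the free measure.

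By Lemma 3 and section 3.3, $Q^{r,s}_\varepsilon$ converges to a continuum measure $\mathbf Q^{r,s}_\varepsilon$. This is $\mathcal P(0)$, weighted and coloured by the same rule.

### 4.3 Comparing two cutoffs

We cannot use (F) for $Q^{r,r}_\varepsilon$ itself. The next lemma recovers the consequence of Lemma 2 that we need.

**Lemma 4.** *Let $D$ be the square, and let $K\subset K'$ be compact discs in $D$ with disjoint boundaries. For $r\le s\le1$ and $\varepsilon_0>0$,*

$$\limsup_{\varepsilon\to0}\limsup_{\delta\to0}Q^{r,r}_\varepsilon(\text{red path from }K\text{ to }\partial K')\le\mathbf Q^{r,s}_{\varepsilon_0}(\text{a red spin cluster meets }K\text{ and }\partial K').$$

*Proof.* We first reveal many blue paths along the boundary, and then use them as the set $S$ in Lemma 2.

*Exploration.* Line the sides of $D$ with disjoint cells congruent to $[-10\varepsilon,10\varepsilon]\times[0,3\varepsilon]$. In each cell put

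$$B=[-3\varepsilon,3\varepsilon]\times[0,\varepsilon],\qquad I=[-\varepsilon,\varepsilon]\times\{0\}.$$

Scan $I$ from right to left, tracing the outer boundary of each new cluster with the cluster on the left. Stop when the trace reaches the top or a vertical side of $B$, or when $I$ is exhausted. Let $\xi_j$ record the exploration of cell $j$.

In the first case the open side $\lambda_j$ of the last trace belongs to a large boundary cluster, so it is blue on $E$. All other revealed open edges are cut off from the rest of the graph by closed edges. Given any family of the $\xi_j$, our measure is therefore of the form $P^r_S(\,\cdot\mid E)$, with the $\lambda_j$ contracted and forming $S$.

Call a cell *good* if its trace ends on the top or the right side of $B$. Then every curve which enters $B$ horizontally from the left, and turns down to the base on the right of $I$, meets $\lambda_j$ from the open side.

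A cell is good whenever $B$ has two blue open vertical crossings, one above $I$ and one to its left. This event is increasing, so (F) and (R) give

$$Q^{r,r}_\varepsilon(\text{cell }j\text{ is good}\mid\xi_i,\ i\ne j)\ge c.\tag{3}$$

*Comparison.* Remove the revealed closed edges, and let $D'$ be the main two-connected component of the remaining graph. It is a lattice domain, and $D'\to D$ as $\varepsilon\to0$, uniformly in $\xi$. Let $S$ consist of the vertices of the $\lambda_j$ in $D'$.

Given $\xi$, drop the conditioning on $E$, on the edges of the $\lambda_j$ being open, and on their vertices outside $D'$ being blue. By (F), this makes red paths more likely. Parts attached at a single vertex then have no influence, so we obtain $P^r_S$ on $D'$. By Lemma 2 we may replace this by $Q^{r,s}_{\varepsilon_0}[S]$ on $D'$.

By section 3.3, this last measure converges to $\mathbf Q^{r,s}_{\varepsilon_0}$ once we know the following. Sample $\xi$, and then a free FK configuration on $D'$. With high probability, every macroscopic cluster approaching the boundary meets $S$.

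*Reaching $S$.* Clusters approaching a corner are negligible by (R). For the others, repeat the proof of Lemma 3 with $\varepsilon\ll\eta$, replacing the attempt in each annulus by three steps.

1. By (R), with probability at least $c$ an open path in the middle third of the annulus joins $\lambda$ to the line of height $3\varepsilon$. Reveal the outermost such path. Choose an unexplored cell next to its endpoint, on its inner side.
2. Condition on the revealed edges and on the records of all other cells. By mixing across the chosen cell, changing its record changes the likelihood of these edges by a bounded factor. By (3), the cell is good with probability at least $c'$.
3. If it is good, take circular arcs about the endpoint, from the revealed path to the line. Continue them downwards and then into $B$ from the left. This family of curves bounds the extremal distance from the open cluster of $\lambda$ to $\lambda_j$. By (R), the two are joined with probability at least $c''$.

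Each attempt succeeds with conditional probability bounded below, and the number of attempts diverges as $\eta\to0$. ∎

### 4.4 The ends of the interface

Suppose that some boundary spins are fixed and others are required to be blue. The edge law is $\phi(\,\cdot\mid C)$. Here $\phi$ is the weighted measure with weight 1 at fixed spins and 2 at the other blue spins, and $C$ is the event that no cluster carries incompatible constraints.

Closing edges preserves $C$. Hence the FKG inequality and (R) give:

**(D)** Given all spins outside a quad, a dual crossing at bounded extremal distance has probability at least $c$.

Consider a *corridor* with a red side, a mixed side, and two ends contained in the balls $B(a,\eta)$ and $B(b,\eta)$. The next argument is of the type introduced by Kesten [16].

**Lemma 5.** *Changing the graph and the boundary spins at the ends changes the law of the spins between the cross-cuts at radius $u$ by an amount which tends to zero in total variation as $\eta/u\to0$.*

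*Proof.* Treat one end at a time. Between radii $\eta$ and $u$ the corridor has extremal length at least $(2\pi)^{-1}\log(u/\eta)$. Cut it into consecutive quads of extremal length of order one.

Take three consecutive quads, numbered from the end. Let $H_i$ be the event that a dual path joins the two sides in the $i$th, and let $A$ depend on the spins beyond the third. By (D), the measure $\mu$ of the model satisfies $\mu(A)\asymp\mu(A\cap H_1\cap H_3)$.

Condition on the dual crossing of the first quad nearest the end, and let $\phi_1$ be the weighted measure beyond it. On $H_3$, the furthest dual crossing of the third quad splits $C$ into two events. The one beyond that crossing is denoted $C'$. The other says that no open path joins the two sides between the crossings, and it has conditional probability at least $c$. Therefore

$$\mu(A\cap H_3\mid\text{first crossing})\asymp\frac{\phi_1(g_A)}{\phi_1(C)},\qquad g_A=\mathbf 1_{H_3\cap C'}\,\mu(A\mid\text{edges}).$$

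The function $g_A$ depends only on edges in and beyond the third quad. Mixing across the second gives $\phi_1(g_A)\asymp\phi_*(g_A)$, for a fixed measure $\phi_*$ which does not depend on the end. Normalising, we find that any two ends give comparable values of $\mu(A)$.

The spins are a Markov field, so each group of quads gives a chance at least $c$ to couple them. The number of groups diverges. ∎

The same argument in an annulus shows that the spin law in an interior ball has bounded density with respect to the law in the plane.

**Lemma 6.** *The curves $\gamma_\delta$ satisfy the crossing condition of Kemppainen and Smirnov [17]. They are tight, and their subsequential limits are Loewner curves, with convergent driving functions.*

*Proof.* Stop the curve, and consider a long quad whose sides are both red or both blue. Cut it into three. By (D), dual paths join the sides in both outer parts with probability at least $c$.

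Between the extreme such paths there are no incompatible constraints. By (R), an open path joins the sides in the middle part with conditional probability at least $c$. It has the colour of the sides, and so blocks the interface. Repeating this along a longer quad gives the condition. ∎

## 5 Results

### 5.1 Removing the cutoff

**Proposition 7.** *Let $r\in\{2/3,1/2\}$ and let $K\subset D$ be compact. Under $\mathbf Q^{r,r}_\varepsilon$, the set $K$ lies in a single blue region $O$ with probability tending to one as $\varepsilon\to0$. Given $O$, its contents have the law described in section 3.2.*

*Proof.* A red cluster touching $\partial D$ lies in a red region. Thus $E$ does not depend on the contents of the blue regions, which proves the second claim.

For the first, conformal invariance lets us take $D$ to be the square and $K$ a large disc. We show that

$$\lim_{K'\uparrow D}\ \limsup_{\varepsilon\to0}\ \limsup_{\delta\to0}\ Q^{r,r}_\varepsilon(\text{red path from }K\text{ to }\partial K')=0.\tag{4}$$

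This suffices. By (4), no red spin cluster attached to the boundary meets $K$. By (R) and (F), a blue cluster joins $K$ to the boundary with high probability when $K$ is large, so none surrounds $K$ either.

*The case $r=2/3$.* Apply Lemma 4 with $s=1$. Take $\varepsilon_0$ so small that every boundary cluster meeting $K'$ is large. A red spin cluster meeting $K$ and $\partial K'$ then contains a chain of red clusters from near $K$ to near $\partial K'$, none of which touches $\partial D$. Lemma 1 with $(\rho,r)=(0,2/3)$ gives (4).

*The case $r=1/2$.* Apply Lemma 4 with $s=2/3$. The uncoloured loops of $\mathbf Q^{1/2,2/3}_{\varepsilon_0}$ have the same law as those of $\mathbf Q^{2/3,2/3}_{\varepsilon_0}$. By the first case, they form a copy of $\mathcal P(-2/5)$ in a region $O$ which exhausts $D$ as $\varepsilon_0\to0$.

The boundary clusters of $O$ are blue under $\mathbf Q^{2/3,2/3}_{\varepsilon_0}$, and they approach $\partial D$. By Lemma 3, those meeting $K'$ touch $\partial D$ with high probability. They are then blue under $\mathbf Q^{1/2,2/3}_{\varepsilon_0}$ as well.

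A red chain across $K'\setminus K$ therefore uses only interior clusters of $\mathcal P(-2/5)$. Let $\varepsilon_0\to0$, and apply Lemma 1 with $(\rho,r)=(-2/5,1/2)$. ∎

### 5.2 Mixed boundary conditions

**Theorem 2.** *Let $D_\delta\to D$ and fix $0\le t<1$. In the critical three-state Potts model with free boundary, give each boundary spin equal to 1 the extra weight $t$. Then $\mathcal R_\delta$ converges in law to the set $\mathcal R$ of $\mathcal M_D$.*

The case $t=0$ is the mixed boundary condition. For $t>0$ the theorem expresses the flow from free to mixed predicted in [3].

*Proof.* First let $t=0$.

*A redder measure.* By Lemma 2, the mixed measure is bluer than $Q^{2/3,2/3}_\varepsilon$. By Proposition 7, the limit of the latter contains a copy of $\mathcal M_O$, where $O$ exhausts $D$ as $\varepsilon\to0$.

*A bluer measure.* Split the outer dual vertex into one leaf for each boundary edge. Let $N$ count the clusters touching the boundary, and $N^*$ the dual clusters containing a leaf. By planarity, $N+N^*$ is one more than the number of boundary edges. The mixed edge law is the wired law weighted by $2^N$, or equivalently by $2^{-N^*}$.

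Replace this weight by $2^{-k^*}$, where $k^*$ counts only the large dual clusters containing a leaf. Keep the same colouring rule. The new measure has density proportional to $2^{N^*-k^*}$ with respect to the mixed one.

The number $N^*-k^*$ is determined by the boundary clusters, which are blue. It cannot decrease when an edge is opened. By (F), the new measure is bluer than the mixed one.

By Lemma 3 and section 3.3, the new measure has a scaling limit. Its *dual* clusters have the law of the clusters of $\mathbf Q^{1/2,1/2}_\varepsilon$. By Proposition 7, they form a copy of $\mathcal P(-4/5)$ in a region $O^*$ which exhausts $D$.

By (1), the primal configuration in $O^*$ is $\mathcal P(-2/5)$. No dual cluster surrounds $O^*$, so the primal boundary clusters of $O^*$ belong to the wired cluster and are blue. The other primal clusters are blue with probability $2/3$. Thus $O^*$ contains a copy of $\mathcal M_{O^*}$.

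*The two bounds agree.* By (4), and by blue crossings of a thin collar, red paths of any fixed diameter stay in a compact subset of $D$ with high probability. This holds for the redder measure and hence for all three.

The normalised conformal maps from $D$ to $O$ and $O^*$ tend to the identity on compact sets. So for both bounds $\mathcal R$ converges in law to that of $\mathcal M_D$ as $\varepsilon\to0$. The set $\mathcal R_\delta$ of the mixed measure lies stochastically between them, and has the same limit.

*The case $t>0$.* Expand $\prod_v\big(t+(1-t)\mathbf 1_{v\text{ blue}}\big)$ over the boundary. This writes the model as a mixture of measures $P^{2/3}_S$. Each boundary vertex belongs to $S$ with conditional probability at least $2(1-t)/3$.

Each $P^{2/3}_S$ lies between $Q^{2/3,2/3}_\varepsilon[S]$ and the mixed measure. Large boundary clusters of the free measure contain many boundary vertices, so they meet an independent copy of $S$ with high probability. The same two bounds therefore apply in the limit. ∎

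### 5.3 Fluctuating boundary conditions

We now prove Theorem 1. Write $\mu_{\Omega_\delta}$ for the measure with fluctuating boundary conditions.

*Step 1: test events.* Let $F$ be a closed Jordan region which straddles $R$ and is disjoint from $L$. Let $X$ be the event that the red spin cluster of $L$ meets $F$. Up to one lattice spacing, this says that $\gamma_\delta$ meets $F$. Let $p(\Omega,F)$ be the probability that $\mathrm{SLE}_\kappa$ meets $F$.

Let $Y_u$ be the event that a red path joins $F$ to $B(a,u)\cup B(b,u)$. Given $\gamma_\delta$, the domains on its two sides have red and mixed boundary conditions. By Lemma 6, returns of $\gamma_\delta$ to the small balls are unlikely. By (R), open paths around each ball join $\gamma_\delta$ to $L$ and to $R$ with high probability.

Consequently, with probability tending to one as $u\to0$, the events $X$ and $Y_u$ coincide, and no other interface joins the two balls.

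*Step 2: comparing approximations.* Let $\Omega^1\subset\Omega^2$ share the arc $R$. Suppose that their left arcs meet only at $a$ and $b$, and that $F$ avoids the region between these arcs. We claim that, for any lattice approximations of the two domains,

$$\limsup\mu_{\Omega^2_\delta}(X)\le\liminf\mu_{\Omega^1_\delta}(X).\tag{5}$$

The two lattice approximations of $R$ need not be related.

Put $D=\Omega^2$. For $i=1,2$, complete the right arc of $\Omega^i_\delta$ to a lattice domain $D^i_\delta\to D$. Lemma 5 allows us to redraw the arcs within $o(1)$ of $a$ and $b$ for this purpose. Let $m^i$ be the mixed measure on $D^i_\delta$.

Take a thin compact quad between the two left arcs, with ends in $B(a,\eta)$ and $B(b,\eta)$, where $\eta\ll u$. Let $T$ be the event that a red path crosses it from end to end. By (R), $m^i(T)$ is bounded below: take an open crossing, surround it by a dual circuit and colour it red. By Theorem 2,

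$$\lim m^1(Y_u\mid T)=\lim m^2(Y_u\mid T).\tag{6}$$

On $T$, condition on the leftmost red crossing, and on all spins outside the corridor between it and the right arc. The event $Y_u$ is determined in this corridor, outside the two balls. By Lemma 5, its probability is close to that for fluctuating boundary conditions with the crossing, extended to $a$ and $b$, as left arc.

By (F), moving the red arc towards $R$ makes $Y_u$ more likely. Hence

$$\mu_{\Omega^2_\delta}(Y_u)\le m^2(Y_u\mid T)+o(1),\qquad m^1(Y_u\mid T)\le\mu_{\Omega^1_\delta}(Y_u)+o(1).$$

Together with (6) and step 1, this proves (5). The red arcs entered only through monotonicity, so their shape at the lattice scale is irrelevant.

*Step 3: approximations with a known limit.* Place $\Omega$ inside a large square with free boundary conditions. Consider an interface between two of its boundary points, with the convention that its blue side is a nearest-neighbour path. It converges to $\mathrm{SLE}_\kappa(-5/3;-1)$.

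Draw a simple guide path from its starting point to $b$, outside $\Omega$. Continue it within $\eta$ of $\partial\Omega$ in three stretches:

1. along $R$ from $b$ to $a$;
2. along $L$ from $a$ to $b$;
3. after a hairpin turn inwards, along $L$ from $b$ back to $a$.

The domain lies to the right of the first stretch and to the left of the third. By the support theorem [18] and absolute continuity, the interface follows the guide to any given accuracy with probability bounded below. Condition on this event and stop at the end of the guide.

Between the first and third stretches we have a corridor with a mixed right side and a red left side. Parts attached at a single blue vertex have no influence, by the symmetry exchanging spins 2 and 3. By Lemma 5, the corridor agrees away from its ends, with high probability, with a fluctuating model on a lattice domain close to $(\Omega;a,b)$.

By step 1, the average of $\mu(X)$ over these domains is close to the probability that the continued interface meets $F$ before $B(b,u)$.

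As $\eta\to0$, the slit domain converges to $\Omega$ in the sense of Carathéodory. The tip converges to $a$, while both force points and the target converge to $b$. In half-plane coordinates the force points go to infinity, so the drift vanishes and the continuation converges to $\mathrm{SLE}_\kappa$.

The average of $\mu(X)$ therefore tends to $p(\Omega,F)$. So every $\Omega$ has approximations along which $\liminf\mu(X)\ge p(\Omega,F)$, and others along which $\limsup\mu(X)\le p(\Omega,F)$.

*Step 4: conclusion.* Choose $\Omega^-\subset\Omega\subset\Omega^+$ as in step 2. Apply (5), using the approximations of $\Omega^\pm$ from step 3. For an arbitrary approximation of $\Omega$, we get

$$p(\Omega^+,F)\le\liminf\mu_{\Omega_\delta}(X)\le\limsup\mu_{\Omega_\delta}(X)\le p(\Omega^-,F).$$

Letting $\Omega^\pm\to\Omega$ gives $\mu_{\Omega_\delta}(X)\to p(\Omega,F)$.

Let $\gamma$ be a subsequential limit from Lemma 6. The probabilities of avoiding the sets $F$ determine the law of its right boundary. That boundary is therefore an $\mathrm{SLE}_\kappa$, a simple curve meeting $\partial\Omega$ only at $a$ and $b$.

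An interior double point of $\gamma$ would give four arms of alternating colours. This is excluded by the exponent $143/60>2$ and the remark after Lemma 5. Returns to $a$ and $b$ are excluded by Lemma 6.

So $\gamma$ visits each point of its right boundary exactly once. The times of these visits form an interval containing the initial and final times. Hence $\gamma$ equals its right boundary, and Theorem 1 follows. ∎

## 6 Summary and Conclusions

The hypothesis of [1] holds on the square lattice. In particular, the driving function converges to $\sqrt{10/3}\,B_t$, and the limiting curve has dimension $17/12$ [19]. The probability of passing to the left of a point converges to Schramm's formula [20],

$$\frac12+\frac{\Gamma(6/5)}{\sqrt\pi\,\Gamma(7/10)}\;y\;{}_2F_1\!\left(\tfrac12,\tfrac65;\tfrac32;-y^2\right),$$

where $y=\operatorname{Re}z/\operatorname{Im}z$ in half-plane coordinates. The left-right asymmetry measured in [1] therefore vanishes in the limit.

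The proof uses the preprint [8] only through the convergence of the plane FK loops at $q=3$. It gives no rate of convergence and no asymptotics for the number of steps. We have not treated the triangular lattice, or the "fixed" boundary conditions also simulated in [1].

## Appendix A: The correlation inequality

Let $Z_q(U)$ be the free FK partition function, with edge weight $\sqrt3$ and cluster weight $q$, of the graph induced by a vertex set $U$. Under $P^r$, the blue set $U$ has weight $Z_{3r}(U)\,Z_{3(1-r)}(U^c)$. For our two values of $r$, both cluster weights are at least 1.

For $q\ge1$, the FK weight is log-supermodular in the edges. The four functions theorem then gives

$$Z_q(U\cup V)\,Z_q(U\cap V)\ge Z_q(U)\,Z_q(V).$$

So the law of $U$ satisfies the FKG lattice condition, which is preserved by fixing colours.

Given $U$, the blue and red edges are independent FK configurations, each positively associated. The first increases stochastically with $U$ and the second decreases. Splitting a covariance into its conditional part and the covariance of the conditional means proves (F).

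## Appendix B: From the plane to a bounded domain

The theorem of [8] states that the collection of all FK loops of the plane measure converges to whole-plane nested $\mathrm{CLE}_{\kappa'}$, in the uniform matching topology on loops. We deduce convergence in $D$. By duality it suffices to treat a wired configuration $\omega$, extended by open edges outside its domain. Fix large compact discs $K\subset K'\subset D$.

*Two reference configurations.* Take thin annuli $A^-$ just inside $\partial D$ and $A^+$ just outside it. In the plane, condition on a loop winding around $A^\pm$ with its open side inwards. By (R), this has probability bounded below.

Inside the outermost such loop we have a wired configuration $\omega^\pm$, and stochastically $\omega^+\le\omega\le\omega^-$. By [8] and the Markov property of CLE, the loops of $\omega^\pm$ in the central component $U^\pm$ converge to a nested CLE in $U^\pm$. The choice of the open side is independent of the limit, by self-duality.

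*Agreement on $K'$.* Assign Potts spins, with the wired cluster red. The pockets of a wired CLE avoid its boundary. So for thin annuli, the limiting wired cluster of $\omega^+$ separates a neighbourhood of $K'$ from a neighbourhood of $A^-$ with high probability. For small $\delta$, the lattice cluster then contains a chain of vertices surrounding $K'$, with steps of length $o(1)$.

A blue nearest-neighbour path from $K'$ to $A^-$ would cross one step an odd number of times. It would separate two open arms of the wired cluster, giving six arms in the pattern $100100$. This has vanishing probability; compare [21].

There is therefore a red circuit around $K'$, with diagonal steps allowed. Explore the colours from outside in a monotone coupling, using (F). The outermost such circuit is red in all three models, so they may be taken equal inside it. Thus the three edge laws on $K'$ are close in total variation.

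Removing the common part of two ordered laws preserves their order. We may therefore couple $\omega^+\le\omega\le\omega^-$ so that they agree on $K'$ with high probability.

*Matching the loops.* Consider the loops meeting $K$. Those inside $K'$ are common to the three configurations. The others consist of common arcs across $K'$, joined outside $K$.

If $K'$ is large, these other loops of $\omega^+$ are outermost with high probability, because pockets avoid the boundary. The arcs then border the wired cluster in all three configurations. Two arcs lie on the same loop exactly when their dual sides are connected.

The numbers of loops meeting $K$ therefore satisfy $n^+\le n\le n^-$. As the annuli shrink, $n^+$ and $n^-$ have the same limiting law, that of CLE in $D$. So all three numbers agree with high probability, and $\omega$ groups the arcs as $\omega^+$ does. The cyclic order also agrees, since it is fixed by a dual tree of $\omega$ joining the arcs, and this tree is present in $\omega^+$.

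If $K$ is large, (R) excludes long dual paths outside $K$. The joining arcs and the remaining loops are then small, so the loops of $\omega$ are uniformly close to those of $\omega^+$. Finally, the conformal maps from $D$ to $U^+$ tend to the identity on compact sets. Hence the loops of $\omega$ converge to nested CLE in $D$.
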